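# Singular support in mixed characteristic: existence and holonomicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every constructible étale complex on a regular arithmetic scheme $X$ has a singular support in Saito's Frobenius–Witt cotangent bundle, and that its dimension is at most $\dim X$. The dimension bound combines Saito's additivity theorem for ramification groups with a family of perfectoid discs along which $p$ itself moves.

## 1. Introduction

Fix a prime $p$ and a finite field $\Lambda$ of characteristic different from $p$. A *sheaf* is an object of $D^b_c(-,\Lambda)$. For a scheme $X$ put $X_0=(X\otimes\mathbf F_p)_{\rm red}$. Witt vectors are denoted by $\mathbf W$.

Beilinson [Be] proved that a sheaf on a smooth variety over a field has a singular support, whose dimension is that of the variety. For a regular scheme $X$ of mixed characteristic, Saito [S2, S3] constructed a substitute for the cotangent bundle. It is a vector bundle on $X_0$, which we denote by $T^*X$. He defined what it means for a sheaf to be micro-supported on a closed conical subset of $T^*X$, and left open whether a smallest such subset exists.

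The best earlier results known to me are the following.

- Saito [S3] computed the singular support in special cases, including certain Kummer sheaves.
- Saito [S4] introduced a relative variant and proved that its *saturation* exists. He obtains the singular support itself conditionally, assuming an expected property of tensor products and that $X$ is sufficiently ramified over the base.
- Hu and Yang [HY] studied a relative singular support. Its existence requires universal local acyclicity over the base.
- Ooe [O] constructed a characteristic cycle in $T^*X$ for rank one sheaves on arithmetic surfaces.

We prove existence unconditionally, together with the analogue of Beilinson's dimension bound.

**Theorem A (existence).** *Let $X$ be a regular noetherian $\mathbf Z_{(p)}$-scheme such that $X_0$ is of finite type over a field with a finite $p$-basis. For every sheaf $\mathcal F$ on $X$ there is a smallest closed conical subset $SS(\mathcal F)\subset T^*X$ on which $\mathcal F$ is micro-supported.*

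**Theorem B (holonomicity).** *Let $\mathcal O$ be a discrete valuation ring of characteristic $0$ with perfect residue field of characteristic $p$. Let $X$ be regular and of finite type over $\mathcal O$. Then $\dim SS(\mathcal F)\le\dim X$ for every sheaf $\mathcal F$ on $X$.*

There is no restriction on the rank or ramification of $\mathcal F$, or on the reduction of $X$. The main step is the following result.

**Theorem C.** *Let $k$ be algebraically closed of characteristic $p$, let $X$ be smooth over $\mathbf W(k)$, and let $\mathcal F$ be a sheaf on $X$. Over a dense open subset of $X_0$, every fibre of $SS(\mathcal F)$ is contained in a finite union of lines.*

The bound in Theorem B is attained by a skyscraper sheaf at a closed point of $X_0$, whose singular support is the whole fibre. For $X$ flat over $\mathcal O$, the constant sheaf gives the zero section, which has dimension one less. So singular supports are not equidimensional in general. I do not prove a lower bound for their components, nor construct a characteristic cycle.

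**Method.** Theorem A follows from a reduction to hypersurfaces.

The idea behind Theorem C comes from Saito's work on graded quotients of ramification groups [S1]. Perturb the equations of a wildly ramified extension at the critical radius. The result is an *additive* cover of a tangent space that includes the arithmetic direction, and a generic tangent vector detects the whole graded quotient.

We turn this into a vanishing theorem for cohomology. In equal characteristic, one would realize the perturbation on a dilatation of $X\times X$, which has two projections to $X$ [S5]. Here we realize it on a perfectoid space whose second projection exists only after tilting. Its fibres are discs of the kind that occur in the Fargues–Fontaine curve. Hattori [Ha] earlier used tilting to compare Abbes–Saito spaces.

Finally, Theorem B follows from Theorem C by Beilinson's Radon–Veronese method. The Radon transform was used in mixed characteristic in [S4].

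## 2. Existence

### 2.1. Definitions and standard facts

In §§2.1–2.2, schemes satisfy the hypotheses of Theorem A, and morphisms are separated of finite type.

The bundle $T^*X$ is attached to the module of Frobenius–Witt differentials. Its universal derivation $\delta$ satisfies
$$\delta(bb')=b^p\delta b'+b'^p\delta b,\qquad \delta(b+b')=\delta b+\delta b'-\tfrac{(b+b')^p-b^p-b'^p}{p}\,\delta p .$$
We use the following facts from [S2, §§2–3].

**(W1)** For $x\in X_0$, the map $\delta$ induces an injection $F^*(\mathfrak m_x/\mathfrak m_x^2)\to T_x^*X$, where $F$ is Frobenius. It is bijective if $k(x)$ is perfect.

**(W2)** Let $Y\subset X$ be regular of codimension $c$ and cut out by $f_1,\dots,f_c$. Then $T^*X|_{Y_0}\to T^*Y$ is surjective, and its kernel has basis $\delta f_1,\dots,\delta f_c$.

**(W3)** For $h:Y\to X$, the cokernel of $h^*:T^*X\times_{X_0}Y_0\to T^*Y$ is $F^*\Omega^1_{Y/X}|_{Y_0}$. The map $h^*$ is injective at $y$ if and only if $h$ is smooth at $y$.

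Let $C\subset T^*X$ be closed and conical. A morphism $h:Y\to X$ is *$C$-transversal* if the kernel of $h^*$ meets the pull-back of $C$ only within the zero section. This is an open condition on $Y_0$.

The morphism $h$ is *$\mathcal F$-transversal* if the canonical map
$$c_{\mathcal F,h}:h^*\mathcal F\otimes Rh^!\Lambda\to Rh^!\mathcal F$$
is an isomorphism.

Following [S3, Definition 3.1.1], $\mathcal F$ is *micro-supported on $C$* if both of the following hold:

1. $C$ contains the zero section over $\operatorname{supp}\mathcal F\cap X_0$;
2. every $C$-transversal $h:Y\to X$ is $\mathcal F$-transversal on a neighbourhood of $Y_0$.

We also use two facts from [S3, §1.1].

**(T1)** Smooth morphisms are $\mathcal F$-transversal. Every morphism is transversal for a locally constant sheaf. If $g$ is smooth, then $gh$ is $\mathcal F$-transversal if and only if $h$ is $g^*\mathcal F$-transversal.

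**(T2)** Let $q:Z\to X$ be proper and let $h:Y\to X$ be transversal to $q$. Let $q',h'$ be their base changes. Then $c_{Rq_*\mathcal G,h}$ is identified with $Rq'_*(c_{\mathcal G,h'})$.

### 2.2. Hypersurface tests

A *test* on $X$ consists of a smooth morphism $g:P\to X$, a closed point $z\in P_0$, and a function $f$ on $P$ such that:

- $f\in\mathfrak m_z\smallsetminus\mathfrak m_z^2$, and $H=\{f=0\}$ is regular;
- $\delta f(z)=g^*\xi$ for some $\xi\in T^*X\otimes k(z)$.

The covector $\xi$ is unique and nonzero, and it spans the kernel of the cotangent map of $H\to X$ at $z$. If the first condition holds but the second does not, then $H\to X$ is smooth at $z$, by (W2) and (W3).

The test *passes* if $H\to X$ is $\mathcal F$-transversal near $z$. Otherwise it *fails*. The next proposition proves Theorem A.

**Proposition 2.1.** *Let $C$ be the smallest closed conical subset containing the zero section over $\operatorname{supp}\mathcal F\cap X_0$ and the covectors of all failing tests. Then $C$ is the smallest closed conical subset on which $\mathcal F$ is micro-supported.*

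*Proof.* Suppose $\mathcal F$ is micro-supported on $C'$. For a test with covector outside $C'$, the map $H\to X$ is $C'$-transversal near $z$, so the test passes. Hence $C\subset C'$.

Conversely, let $h:Y\to X$ be $C$-transversal and let $y\in Y_0$ be a closed point. Near $y$, factor $h$ as a closed immersion $i:Y\to P$ followed by a smooth map $g:P\to X$. Put $\mathcal G=g^*\mathcal F$. We may assume that $Y$ has codimension $c\ge1$ and is cut out by $f_1,\dots,f_c$. Consider
$$\rho:H=\Big\{\sum a_jf_j=0\Big\}\subset P\times\mathbf P^{c-1}\longrightarrow P .$$
Away from $Y$ this is a $\mathbf P^{c-2}$-bundle. Above $Y$, its equation is part of a regular system of parameters. So $H$ is regular.

Let $z$ be a closed point of $\rho^{-1}(y)$. In an affine chart of $\mathbf P^{c-1}$, the differential of the equation at $z$ is $\sum a_j(z)^p\delta f_j$. There are two cases.

- This vector does not come from $T^*X$. Then $H\to X$ is smooth at $z$.
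- It equals $g^*\xi$. Then $\xi\neq0$ and $h^*\xi=0$, so $\xi\notin C$. We have a test, and it passes.

In both cases $\rho$ is $\mathcal G$-transversal near $z$. Since $\rho$ is proper, we may shrink $P$ around $y$ so that $\rho$ is $\mathcal G$-transversal everywhere.

Call a sheaf $\mathcal E$ on $P$ *good* if the product map
$$\mathcal G\otimes R\mathcal Hom(\mathcal E,\Lambda)\to R\mathcal Hom(\mathcal E,\mathcal G)$$
is an isomorphism. Good sheaves form a triangulated subcategory containing all Tate twists of $\Lambda$. For a proper map $q$ to $P$, duality and the projection formula identify the product map for $\mathcal E=Rq_*\Lambda$ with $Rq_*(c_{\mathcal G,q})$. Thus $R\rho_*\Lambda$ is good.

Powers of the hyperplane class give a distinguished triangle
$$\bigoplus_{j=0}^{c-2}\Lambda(-j)[-2j]\to R\rho_*\Lambda\to i_*\Lambda(1-c)[2-2c]\to. \tag{2.1}$$
Indeed, by proper base change the first arrow is an isomorphism off $Y$, and the projective bundle formula computes its cone on $Y$.

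Therefore $i_*\Lambda$ is good, so $i_*(c_{\mathcal G,i})$ is an isomorphism. By (T1), $h$ is $\mathcal F$-transversal near $y$. ∎

### 2.3. Functoriality

From here through §6.2, $k$ is algebraically closed, $S=\operatorname{Spec}\mathbf W(k)$, and the schemes carrying sheaves are regular of finite type over $S$. We describe closed subsets by their $k$-points.

The covectors of failing tests are stable under $k^\times$. So $SS(\mathcal F)$ is the union of their closure and the zero section over the support.

If $X$ is smooth over $S$, let $\mathcal V\subset T^*X$ be the line subbundle spanned by $\delta p$. If $t_1,\dots,t_n$ are étale coordinates, then $\delta p,\delta t_1,\dots,\delta t_n$ is a basis of $T^*X$.

**Lemma 2.2.**

(a) *In a distinguished triangle, the singular support of each term lies in the union of those of the other two.*

(b) *If $g$ is smooth, then $SS(g^*\mathcal F)\subset g^*SS(\mathcal F)$. Equality holds if $g$ is étale.*

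(c) *Let $q:Z\to X$ be smooth and proper, and let $\xi\in SS(Rq_*\mathcal G)_x$. Then $q^*\xi\in SS(\mathcal G)_z$ for some $z\in q^{-1}(x)$.*

(d) *Let $i:X\to X'$ be a closed immersion. A covector of $X'$ that restricts to a nonzero element of $SS(\mathcal F)$ lies in $SS(i_*\mathcal F)$.*

*Proof.* (a) A test that passes for two of the terms passes for the third.

(b) By (T1), the hypersurface of a failing test for $g^*\mathcal F$ is not $\mathcal F$-transversal. In particular it is not smooth over the target of $g$, so it gives a failing test for $\mathcal F$. If $g$ is étale, failing tests also pull back to failing tests. Inverse image under an open map commutes with closure, which gives equality.

(c) The set of $\xi$ satisfying the conclusion is closed, by properness. It contains the zero section over the support. By (T2), a test on $X$ passes if its base change to $Z$ passes at every closed point of the fibre. So the set contains all failing covectors.

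(d) The map $T^*X'|_{X_0}\to T^*X$ is open. It therefore suffices to treat a lift $\xi'$ of the covector of a failing test $(P,z,f)$. Near $z$, lift $P$ to a smooth $X'$-scheme $P'$, and lift $f$ to $f'$. By (W1) and (W2), we can change $f'$ by an element of the ideal of $P$ so that $\delta f'(z)$ is the pull-back of $\xi'$. Near $z$, the hypersurface $\{f'=0\}$ meets $P$ transversally in $\{f=0\}$. By (T2), the test $(P',z,f')$ fails for $i_*\mathcal F$. ∎

## 3. The input from ramification theory

Let $X$ be smooth over $S$. Let $\mathcal O_K$ be its strict henselization at a generic point of $X_0$. It has uniformizer $p$ and separably closed residue field $k_K$. To *shrink* $X$ means to replace it by an affine étale neighbourhood $\operatorname{Spec}A$ of this geometric point.

Let $L/K$ be a finite Galois extension with group $G$. Let $(G^r)$ be the non-logarithmic ramification filtration of Abbes and Saito [AS], and put $G^{r+}=\bigcup_{s>r}G^s$. Then $G^{1+}$ is the wild inertia group. Fix a rational number $r>1$ with $G^{r+}=1$.

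Choose $u_1,\dots,u_m\in\mathcal O_L$ whose differentials form a basis of $\Omega^1_{\mathcal O_L/\mathcal O_K}\otimes k_L$. Since $k_L/k_K$ is purely inseparable, they generate $\mathcal O_L$. By regularity,
$$\operatorname{Spec}\mathcal O_L=\{f_1=\dots=f_m=0\}\subset Q=\operatorname{Spec}\mathcal O_K[u][1/f_0]$$
for suitable polynomials $f_j\in\mathcal O_K[u]$. We may assume that $f=(f_1,\dots,f_m):Q\to\mathbf A^m$ is quasi-finite and flat. By the choice of the $u_i$, all $\partial f_j/\partial u_i$ with $j\ge1$ vanish at the closed point of $\operatorname{Spec}\mathcal O_L$.

The following is [S1, Proposition 3.3.6, Theorems 4.1.1 and 4.3.3, Proposition 2.1.6], written in coordinates.

**Theorem 3.1 (Abbes–Saito; Saito).** *Let $K'/K$ be a sufficiently large finite extension. Let $\gamma\in\mathcal O_{K'}$ satisfy $\gamma^N=p^{Nr}$, where $N$ is the denominator of $r$. Let $Z$ be the normalization of $\operatorname{Spec}\mathcal O(Q_{\mathcal O_{K'}})[f/\gamma]$.*

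*Then $a=f/\gamma:Z\to\mathbf A^m_{\mathcal O_{K'}}$ is étale along the closed fibre. The geometric closed fibre of $Z$ is a disjoint union of $[G:G^r]$ covers of $\mathbf A^m$, each of the form*
$$w_\nu^p-w_\nu=\lambda_\nu(a)\qquad(1\le\nu\le\sigma). \tag{3.1}$$
*Here $p^\sigma=|G^r|$, and the $\lambda_\nu$ are linear forms that are linearly independent over $\mathbf F_p$.*

Enlarge $K'$ so that this description holds over its residue field. Replace $Z$ by a principal open neighbourhood of its closed fibre on which $a$ is étale. All these data are of finite presentation. After shrinking $X=\operatorname{Spec}A$, we therefore have the following.

**(D1)** The scheme $\overline V=\{f=0\}\subset Q=\operatorname{Spec}A[u][1/f_0]$ is finite flat over $X$. Its generic fibre $V$ is a $G$-torsor over $U=X[1/p]$, and $\overline V_0\to X_0$ is radicial. At every point of $\overline V_0$, the matrix $\partial f/\partial u$ vanishes and $\delta f_1,\dots,\delta f_m$ are linearly independent. (Independence holds at the generic point by (W2).)

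**(D2)** There are a nonzero finite free $A$-algebra $A'$, an element $\gamma\in A'$ with $\gamma^N=p^{Nr}$, and an affine $A'$-scheme $Z$. There are an étale map $a:Z\to\mathbf A^m_{A'}$ and a map $u:Z\to Q_{A'}$ with $f(u)=\gamma a$. The map $u$ is an open immersion after inverting $p$.

**(D3)** Over $D=(\operatorname{Spec}A')_0$, the scheme $Z$ is a disjoint union of $[G:G^r]$ covers (3.1), with coefficients in $\mathcal O(D)$. For each of these covers, every nontrivial $\mathbf F_p$-linear combination of its forms $\lambda_\nu$ is nonzero at every point of $D$. Let $\Sigma$ be the finite set of all these combinations.

Shrinking further, we fix such data also for the quotient torsor $V/G^r$, with the same $r$. The filtration is compatible with quotients, so $\sigma=0$ for that torsor.

By (D1) and (W3), the $\delta f_j$ are sections of the pull-back of $T^*X$ to $\overline V_0$. Put $\Delta=D\times_{X_0}\overline V_0$, which is finite over $X_0$. For $\lambda=\sum_j l_ja_j\in\Sigma$, define
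$$\xi_\lambda=\sum_j l_j^p\,\delta f_j:\ \Delta\to T^*X .$$
This covector is nowhere zero. Let $C_r\subset T^*X$ be the union of the lines spanned by the values of all the $\xi_\lambda$. It is closed and conical, and each of its fibres is a finite union of lines.

## 4. A vanishing theorem

Keep the data of §3. Let $M$ be a finite-dimensional $\Lambda$-representation of $G$ with $M^{G^r}=0$. Let $\mathcal L$ be the associated local system on $U$.

**Theorem 4.1.** *Let $Y$ be smooth over $S$, and let $h:Y\to X$ be a $C_r$-transversal $S$-morphism. Let $j_Y:Y[1/p]\to Y$ be the inclusion. Then $Rj_{Y*}h^*\mathcal L$ vanishes on $Y_0$.*

We use these standard results on adic spaces.

**(P1)** The restriction of $R^qj_{Y*}h^*\mathcal L$ to $Y_0$ is the sheaf associated with $Y'\mapsto H^q(\mathcal Y',\mathcal L)$. Here $Y'$ is affine étale over $Y$, and $\mathcal Y'$ is the adic generic fibre of its $p$-adic completion [Hu, Theorem 3.5.13].

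**(P2)** Let $(R^\flat[1/\tau],R^\flat)$ be a perfectoid pair of characteristic $p$ with pseudo-uniformizer $\tau$. Let $R$ be the quotient of $\mathbf W(R^\flat)$ by an element $p-[\tau]\alpha$, with $\alpha$ a unit. Then $(R[1/p],R)$ is a perfectoid pair with the given tilt, and $R/p=R^\flat/\tau$. Tilting identifies the étale sites, functorially [SW, Lectures 6–7].

**(P3)** The étale cohomology of a perfectoid limit of a finite étale tower of affinoids is the colimit of the cohomologies [Sc, Proposition 14.9].

**(P4)** For a quasi-compact quasi-separated map of perfectoid spaces, the stalks of the higher direct images of a local system are the cohomology groups of the geometric fibres. These can be computed over geometric points of rank one [CS, Lemmas 4.4.1 and 4.4.2].

### 4.1. A generic tangent vector

Work near a closed point of $Y_0$. We may assume that $Y=\operatorname{Spec}B$ has étale coordinates $s_1,\dots,s_d$ that are units. For $v=(v_0,\dots,v_d)\in k^{d+1}$, define a linear form on $T^*Y$ by
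$$\langle v,\delta p\rangle=v_0^p,\qquad\langle v,\delta s_i\rangle=v_i^p .$$
Above our point, the $h^*\xi_\lambda$ take finitely many values, all nonzero. We can therefore choose $v$, and then shrink $Y$, so that
$$\langle v,h^*\xi_\lambda\rangle\ \text{ is nowhere zero on }Y\times_X\Delta\ \text{ for all }\lambda\in\Sigma. \tag{4.1}$$
These conditions persist on affine étale $Y$-schemes. By (P1), it suffices to prove that $R\Gamma(\mathcal Y,\mathcal L)=0$.

We first make (4.1) explicit. Regard the $f_j$ as elements of $B[u]$. Let $\kappa\supset k$ be algebraically closed and let $\bar y\in Y(\kappa)$. Let $(h(\bar y),u^0)$ be the unique $\kappa$-point of $\overline V$ above $h(\bar y)$. Let $\tilde y\in Y(\mathbf W(\kappa))$ be the lift of $\bar y$ whose coordinates $s_i$ are Teichmüller representatives. Put
$$c=v_0\cdot\Big(\frac{f(\tilde y,[u^0])}{p}\bmod p\Big)+\sum_{i=1}^dv_i\,\frac{\partial f}{\partial s_i}(\bar y,u^0)\ \in\kappa^m. \tag{4.2}$$

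At the point $(\bar y,u^0)$ of $Y_{\mathbf W(\kappa)}\times\mathbf A^m$, the matrix $\partial f/\partial u$ vanishes. Hence
$$f\equiv f(\tilde y,[u^0])+\sum_i\frac{\partial f}{\partial s_i}\cdot\big(s_i-[s_i(\bar y)]\big)\pmod{\mathfrak m^2}.$$
Since $\delta$ kills $p$-th powers, $\delta(s_i-[s_i(\bar y)])=\delta s_i$ at this point. It follows that $\langle v,h^*\delta f_j\rangle=c_j^p$. So, at any $\kappa$-point of $D$ above $h(\bar y)$,
$$\lambda(c)^p=\langle v,h^*\xi_\lambda\rangle\ne0\qquad(\lambda\in\Sigma). \tag{4.3}$$

### 4.2. Moving in the direction $v$

Let $e$ be the prime-to-$p$ part of $N$. Let $\mathfrak b$ be the $\tau$-adic completion of the perfection of the polynomial ring $(B/p)[\tau^{1/e}]$. It contains $\tau^r$. It is the ring of power-bounded elements of the perfectoid ring $\mathfrak b[1/\tau]$.

A rank one geometric point of $\operatorname{Spa}(\mathfrak b[1/\tau],\mathfrak b)$ is given by a map $\mathfrak b\to\mathfrak o$. Here $\mathfrak o$ is a complete rank one valuation ring with algebraically closed fraction field, and $\tau$ is a pseudo-uniformizer of $\mathfrak o$.

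For $\mathfrak a=\mathfrak b$ or $\mathfrak a=\mathfrak o$, define
$$\mathfrak a^\sharp=\mathbf W(\mathfrak a)/(p-[\tau]),\qquad R(\mathfrak a)=\mathbf W\big(\mathfrak a\langle T^{1/p^\infty}\rangle\big)\big/\big(p-[\tau]-[\tau^rv_0T]\big).$$
In $R(\mathfrak a)$ we have
$$p=[\tau]\big(1+[\tau^{r-1}v_0T]\big), \tag{4.4}$$
and the second factor is a unit because $r>1$. By (P2),
$$\mathbb D(\mathfrak a)=\operatorname{Spa}(R(\mathfrak a)[1/p],R(\mathfrak a))$$
is perfectoid. Its tilt is the perfectoid closed unit disc over $\mathfrak a[1/\tau]$. Setting $T=0$ gives a map $R(\mathfrak a)\to\mathfrak a^\sharp$.

By étaleness of the coordinates, there is a unique $\mathbf W(k)$-algebra map $\phi_0:B\to\mathbf W(\mathfrak a)$ that lifts $B\to\mathfrak a$ and sends $s_i$ to $[s_i]$. Likewise there is a unique $\mathbf W(k)$-algebra map
$$\phi:B\to R(\mathfrak a),\qquad \phi\equiv\phi_0\pmod p,\qquad\phi(s_i)=[s_i]+[\tau^rv_iT].$$
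Put $\varpi=[\tau^r]$. The same uniqueness gives Taylor's formula
$$\phi(b)\equiv\phi_0(b)+\varpi\sum_{i\ge1}[v_iT]\,\phi_0(\partial b/\partial s_i)\pmod{\varpi^2}. \tag{4.5}$$
These constructions are compatible with $\mathfrak b\to\mathfrak o$.

### 4.3. The torsor on one disc

Fix $\mathfrak o$. Let $\kappa$ be its residue field and $\bar y\in Y(\kappa)$ the induced point. Write $R=R(\mathfrak o)$ and $\mathfrak n=\bigcup_n[\tau^{1/p^n}]R$, so that $R/\mathfrak n=\kappa[T^{1/p^\infty}]$. Let $c$ be the vector (4.2).

**Lemma 4.2.** *The torsor $\phi^*V$ over $R[1/p]$ extends to a finite étale $R$-scheme. Its reduction modulo $\mathfrak n$ is the pull-back of $Z_\kappa\to\mathbf A^m_\kappa$ along $a=\mu Tc$. Here $\mu\in\kappa^\times$, and $Z_\kappa$ is the fibre of $Z$ at some $\kappa$-point of $D$ above $h(\bar y)$.*

The proof uses only (D1)–(D3), so the lemma also applies to $V/G^r$.

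*Proof.* **Step 1: lift $Z$ to $\mathbf W(\mathfrak o)$.** Put $\zeta=p-[\tau]$. The ring $\mathfrak o^\sharp$ is a valuation ring with algebraically closed fraction field. So the map $A\to B\to\mathfrak o^\sharp$ induced by $\phi_0$ extends to $A'$. The image of $\gamma$ is $\varpi$ times a root of unity. After rescaling $a$ by that root of unity, we have $f(u)=\varpi a$. In the rescaled coordinates we prove the lemma with $\mu=-1$.

Let $\mathcal B$ be the $p$-adic completion of $\mathcal O(Z)\otimes_{A'}\mathfrak o^\sharp$. By (D2) and (D3), it is finite étale of degree $|G|$ over $\mathfrak o^\sharp\langle a\rangle$, since finiteness can be checked modulo a nilpotent ideal. Its reduction modulo the maximal ideal of $\mathfrak o^\sharp$ is $\overline{\mathcal B}=\mathcal O(Z_\kappa)$.

The ring $\overline{\mathcal B}$ is reduced, and $f(u)=0$ in it. As $\overline V_0\to X_0$ is radicial, $u$ equals the constant $u^0$ in $\overline{\mathcal B}$. Choose a lift $u^1\in\mathfrak o^m$ of $u^0$. Then $u-[u^1]\in[\tau^\epsilon]\mathcal B^m$ for some $\epsilon=1/p^n$.

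Lift $\mathcal B$ to a finite étale algebra $\widetilde{\mathcal B}$ over the $(p,[\tau])$-adic completion $\mathbf W(\mathfrak o)\langle a\rangle$ of $\mathbf W(\mathfrak o)[a]$. Lift $u$ to
$$\tilde u\in[u^1]+[\tau^\epsilon]\widetilde{\mathcal B}^m .$$
Write $f^{\phi_0}$ for $f$ with $\phi_0$ applied to its coefficients. Then
$$f^{\phi_0}(\tilde u)=\varpi a+\zeta\theta\qquad\text{for some }\theta\in\widetilde{\mathcal B}^m. \tag{4.6}$$

**Step 2: $\theta$ is constant on $Z_\kappa$.** Base change along $\mathbf W(\mathfrak o)\langle a\rangle\to\mathbf W(\kappa)\langle a\rangle$. This kills $\varpi$ and $[\tau^\epsilon]$, and it sends $\zeta$ to $p$. Equation (4.6) becomes
$$f(\tilde y,[u^0])=p\,\theta$$
in a ring without $p$-torsion. Hence the image of $\theta$ in $\overline{\mathcal B}^m$ is the constant $f(\tilde y,[u^0])/p\bmod p$.

**Step 3: solve the perturbed equations.** Put $\mathcal B_R=\widetilde{\mathcal B}\otimes_{\mathbf W(\mathfrak o)\langle a\rangle}R\langle a\rangle$. In $R$ we have $\zeta=\varpi[v_0T]$. So (4.5) and (4.6) give
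$$f^{\phi}(\tilde u)=\varpi(a+b),\qquad b\equiv[v_0T]\theta+\sum_{i\ge1}[v_iT]\,(\partial f/\partial s_i)^{\phi_0}(\tilde u)\pmod\varpi .$$
By Step 2 and (4.2), we have $b\equiv Tc$ modulo $\mathfrak n\mathcal B_R$.

Let $\beta\in R^m$ lift $Tc$, and put $a'=a+b-\beta$. After decreasing $\epsilon$, we have $a'\equiv a\pmod{[\tau^\epsilon]}$. The continuous $R$-algebra map
$$R\langle a\rangle\to\mathcal B_R,\qquad a\mapsto a',$$
is therefore finite étale of degree $|G|$ modulo $[\tau^\epsilon]$.

Both rings are $[\tau^\epsilon]$-adically complete and have no $[\tau^\epsilon]$-torsion, so the map is itself finite étale. Indeed, the finite étale lift of its reduction maps to $\mathcal B_R$, and that map is an isomorphism modulo $[\tau^\epsilon]$, hence an isomorphism.

Specializing $a'$ to $-\beta$, we find that
$$\mathcal E=\mathcal B_R/(a+b)$$
is finite étale of degree $|G|$ over $R$. Modulo $\mathfrak n$ it is the pull-back of $Z_\kappa$ along $a=-Tc$.

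**Step 4: identify the generic fibre.** In $\mathcal E$ we have $f^\phi(\tilde u)=0$. Also $f_0^\phi(\tilde u)$ is a unit, since it is one modulo $\mathfrak n$. Thus $\tilde u$ defines a map
$$\operatorname{Spec}\mathcal E[1/p]\to\phi^*V$$
of finite étale $R[1/p]$-schemes of degree $|G|$. The base is connected, because its tilt is a domain. So it suffices to check that the map is bijective on the fibre $T=0$.

Setting $T=0$ gives a map $\mathcal B_R\to\mathcal B$ that sends $\tilde u$ to $u$. It sends $b$ to $0$, because $f(u)=\varpi a$ in $\mathcal B$. Thus the $|G|$ sections of $\mathcal B/(a)\cong(\mathfrak o^\sharp)^{|G|}$ give points of $\mathcal E$ above $T=0$. They are distinct points of $Z$. By the open immersion in (D2), they have distinct coordinates $u$. The map on the fibre is therefore bijective. ∎

**Lemma 4.3.** $R\Gamma(\mathbb D(\mathfrak o),\phi^*\mathcal L)=0$.

*Proof.* By Lemma 4.2, the reduction of $\phi^*V$ is the perfection of a disjoint union of curves
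$$w_\nu^p-w_\nu=\mu\lambda_\nu(c)\,T\qquad(1\le\nu\le\sigma).$$
By (4.3), the scalars $\lambda_\nu(c)$ are linearly independent over $\mathbf F_p$. So each curve is connected, by Artin–Schreier theory. It is also a smooth one-dimensional subgroup of $\mathbf G_a^{\sigma+1}$, hence isomorphic to $\mathbf G_a$. As a cover, it is $T=\alpha(w)$ for a separable additive polynomial $\alpha$ of degree $p^\sigma$.

Lift $\alpha$ to an additive polynomial of the same degree over $\mathfrak o$. It defines a finite étale cover of the perfectoid disc by another perfectoid disc. Finite étale algebras over $R$, over its tilt, and over $R/\mathfrak n$ correspond to each other. So each connected component $\mathbb D'$ of the torsor $\phi^*V$ over $\mathbb D(\mathfrak o)$ has degree $p^\sigma$ and tilts to a perfectoid closed disc over an algebraically closed field. In particular, $R\Gamma(\mathbb D',\Lambda)=\Lambda$.

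Let $G'\subset G$ be the stabilizer of $\mathbb D'$. Lemma 4.2, applied to $V/G^r$, shows that $\phi^*(V/G^r)$ is split. Hence $G'\subset G^r$. Both groups have order $p^\sigma$, so they are equal. Hochschild–Serre now gives
$$R\Gamma(\mathbb D(\mathfrak o),\phi^*\mathcal L)=R\Gamma(G^r,M)=M^{G^r}=0 .\qquad∎$$

### 4.4. Proof of Theorem 4.1

The tilt of $\mathbb D(\mathfrak b)$ projects to $\operatorname{Spa}(\mathfrak b[1/\tau],\mathfrak b)$. Its fibres over rank one geometric points are the tilts of the discs $\mathbb D(\mathfrak o)$. By Lemma 4.3, (P2) and (P4),
$$R\Gamma(\mathbb D(\mathfrak b),\phi^*\mathcal L)=0. \tag{4.7}$$

Put $B_n=B[p^{1/ep^n},s_1^{1/p^n},\dots,s_d^{1/p^n}]$, and let $\mathcal Y_n$ be the generic fibre of its completion. The map $\phi_0$ identifies the $p$-adic completion of $\varinjlim B_n$ with $\mathfrak b^\sharp$, with the roots going to Teichmüller representatives. This can be checked modulo $p$, where it follows from étaleness of the coordinates.

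The covers $\mathcal Y_n\to\mathcal Y_0$ are finite étale of $p$-power degree, and $p$ is invertible in $\Lambda$. By the trace map and (P3), the map
$$H^q(\mathcal Y_0,\mathcal L)\to H^q\big(\operatorname{Spa}(\mathfrak b^\sharp[1/p],\mathfrak b^\sharp),\mathcal L\big) \tag{4.8}$$
is injective.

By (4.4), $\phi$ extends to $B_0$ through
$$p^{1/e}\mapsto[\tau^{1/e}]\big(1+[\tau^{r-1}v_0T]\big)^{1/e}.$$
Composing with $T=0$ gives the above map $B_0\to\mathfrak b^\sharp$. So (4.8) factors through the group $H^q(\mathbb D(\mathfrak b),\phi^*\mathcal L)$, which vanishes by (4.7).

Hence $R\Gamma(\mathcal Y_0,\mathcal L)=0$. Since $\mathcal Y_0\to\mathcal Y$ is a Galois cover, Hochschild–Serre gives $R\Gamma(\mathcal Y,\mathcal L)=0$. ∎

## 5. Proof of Theorem C

By Lemma 2.2(b), we may shrink $X$ around each generic point of $X_0$, as in §3. By Lemma 2.2(a), it then suffices to treat two kinds of sheaves:

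- a constant sheaf on $X_0$;
- $j_!\mathcal L$, where $j:U\to X$ and $\mathcal L$ is attached to a representation $M$ of $G=\operatorname{Gal}(L/K)$.

As $G^{1+}$ is a $p$-group, there is a slope decomposition
$$M=M^{G^{1+}}\oplus\bigoplus_{r>1}M_r,$$
where $G^{r+}$ acts trivially on $M_r$ and $M_r^{G^r}=0$.

Every tame extension of $K$ has the form $K(p^{1/e})$. So after shrinking, the tame summand is pulled back from $S$. The same is true of a constant sheaf on $X_0$. By Lemma 2.2(b), the singular supports of these sheaves lie in $\mathcal V$.

It remains to treat $M=M_r$. Replace $G$ by $G/G^{r+}$ and fix the data of §3. We claim that
$$SS(j_!\mathcal L)\subset C_r\cup\mathcal V,$$
which proves the theorem.

Consider a test whose covector lies outside $C_r\cup\mathcal V$, and let $h:H\to X$ be its hypersurface. At the test point, $\delta p$ is nonzero in $T^*H$. After shrinking $H$, it is therefore smooth over $S$, by (W3), and $h$ is $C_r$-transversal.

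Theorem 4.1, applied to the identity of $X$, gives $j_!\mathcal L=Rj_*\mathcal L$. Let $t$ be the difference of the relative dimensions of $H$ and $X$. Then
$$Rh^!j_!\mathcal L=Rj_{H*}Rh_U^!\mathcal L=Rj_{H*}h^*\mathcal L(t)[2t].$$
By Theorem 4.1 applied to $h$, this vanishes on $H_0$. So does the source of $c_{j_!\mathcal L,h}$. Away from $H_0$, the map $c_{j_!\mathcal L,h}$ is an isomorphism because $\mathcal L$ is locally constant. The test passes, and the claim follows from Proposition 2.1. ∎

## 6. Proof of Theorem B

For $X$ smooth over $S$, we have $T^*X/\mathcal V=F^*\Omega^1_{X_0}$. Relative Frobenius is a universal homeomorphism from the ordinary cotangent bundle of $X_0$ to this bundle. Thus $\xi\in T^*X$ determines an ordinary covector $\bar\xi$ on $X_0$, depending continuously on $\xi$.

### 6.1. The Radon transform

Let $\mathbf P=\mathbf P^N_S$, where now $N\ge2$ is arbitrary, and let $\mathbf P^\vee$ be the dual projective space. Let $\mathcal Q\subset\mathbf P\times_S\mathbf P^\vee$ be the universal hyperplane. Its projections $\pi$ and $\pi^\vee$ are smooth and proper. Put
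$$\mathcal R=R\pi^\vee_*\pi^*,\qquad\mathcal R^\vee=R\pi_*\pi^{\vee*}.$$
For $\xi\in T_x^*\mathbf P\smallsetminus\mathcal V$, let $y(\xi)\in\mathbf P_0^\vee$ be the hyperplane through $x$ with conormal $\bar\xi$. The map $y$ is continuous.

**Lemma 6.1.** *Let $\mathcal G$ be a sheaf on $\mathbf P$. Let $C'\subset SS(\mathcal G)\smallsetminus\mathcal V$ be irreducible and locally closed, with $y(C')$ dense in $\mathbf P_0^\vee$. Then $\dim C'\le N+1$.*

*Proof.* The map $\mathcal Q\times_{\mathbf P^\vee}\mathcal Q\to\mathbf P\times_S\mathbf P$ is a $\mathbf P^{N-1}$-bundle over the diagonal and a $\mathbf P^{N-2}$-bundle elsewhere. The argument for (2.1), together with proper base change, gives the usual inversion triangle
$$\bigoplus_{j=0}^{N-2}s^*Rs_*\mathcal G(-j)[-2j]\to\mathcal R^\vee\mathcal R\mathcal G\to\mathcal G(1-N)[2-2N]\to,$$
where $s:\mathbf P\to S$. The singular support of the first term lies in $\mathcal V$. Hence $C'\subset SS(\mathcal R^\vee\mathcal R\mathcal G)$.

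Let $E$ be the variety of tuples $(x,y,\xi,\eta)$ with
$$(x,y)\in\mathcal Q_0,\qquad\xi\in T_x^*\mathbf P\smallsetminus\mathcal V,\qquad\eta\in T_y^*\mathbf P^\vee,\qquad\pi^*\xi=\pi^{\vee*}\eta .$$
Let $e_1:E\to T^*\mathbf P$ and $e_2:E\to T^*\mathbf P^\vee$ be the projections. By Lemma 2.2(b) and (c),
$$C'\subset e_1\big(e_2^{-1}SS(\mathcal R\mathcal G)\big).$$

At a point of $E$, the pair $(\bar\xi,-\bar\eta)$ is a nonzero conormal vector to $\mathcal Q_0$. Thus $y=y(\xi)$, and dually $(y,\bar\eta)$ determines $x$. Since $\pi^*$ is injective, $(y,\eta)$ also determines $\xi$. So $e_2$ is injective.

By Theorem C, there is a dense open $O\subset\mathbf P_0^\vee$ with $\dim SS(\mathcal R\mathcal G)|_O\le N+1$. The set $C'\cap y^{-1}(O)$ is nonempty and open in $C'$. It lies in $e_1e_2^{-1}(SS(\mathcal R\mathcal G)|_O)$, which has dimension at most $N+1$. ∎

### 6.2. Affine space

**Proposition 6.2.** *Every sheaf $\mathcal F$ on $X=\mathbf A^n_S$ satisfies $\dim SS(\mathcal F)\le n+1$.*

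*Proof.* Suppose that $C$ is an irreducible component of dimension at least $n+2$. It is conical and is not contained in $\mathcal V$. Consider the map $\xi\mapsto k\bar\xi$ from $C\smallsetminus\mathcal V$ to the projectivized ordinary cotangent bundle of $X_0$. Its fibres have dimension at most $2$. So its image contains an irreducible locally closed subset $\Gamma$ of dimension $n$.

Embed $X$ in $\mathbf P=\mathbf P^N_S$ by the monomials of degree at most $3$. Let $\mathcal G$ be the extension of $\mathcal F$ by zero. Let $C'$ be the inverse image of $C\smallsetminus\mathcal V$ under $T^*\mathbf P|_{X_0}\to T^*X$. It is irreducible of dimension at least $N+2$. By Lemma 2.2(b) and (d), it lies in $SS(\mathcal G)\smallsetminus\mathcal V$. We show that $y(C')$ is dense, which contradicts Lemma 6.1.

Points of $\mathbf P_0^\vee$ are nonzero polynomials $\Phi$ of degree at most $3$, up to scalars. Put
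$$I=\{(\Phi,(x,l))\in\mathbf P_0^\vee\times\Gamma:\ \Phi(x)=0\text{ and }d\Phi(x)\text{ spans }l\}.$$
It is a dense open subset of a $\mathbf P^{N-n}$-bundle over $\Gamma$, so it is irreducible of dimension $N$.

Consider $I\times_{\mathbf P_0^\vee}I$. The locus $x=x'$ is the diagonal, of dimension $N$. Polynomials of degree at most $3$ take arbitrary $1$-jets at two distinct points. So the locus $x\ne x'$ has dimension at most $2n+(N-2n)=N$. Therefore $I\to\mathbf P_0^\vee$ is generically finite onto its image, and hence dominant.

Finally, let $(\Phi,(x,l))\in I$. Choose $\xi\in C_x$ with $\bar\xi=d\Phi(x)$. Lift the corresponding conormal vector of the hyperplane $\Phi$ to $\xi'\in T_x^*\mathbf P$. After adding a multiple of $\delta p$, we may assume that $\xi'$ restricts to $\xi$. Then $\xi'\in C'$ and $y(\xi')=\Phi$. So $y(C')$ is dense. ∎

### 6.3. The general case

Let $X$ and $\mathcal O$ be as in Theorem B. The question is local, so we may assume that $X$ is affine and that $T^*X$ has constant rank $d$. By (W1), $\dim X_0\le d\le\dim X$. We prove that $\dim SS(\mathcal F)\le d$.

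Let $\mathcal O'$ be the completed strict henselization of $\mathcal O$, and let $X',\mathcal F'$ be the base changes. The morphism $\mathcal O\to\mathcal O'$ is regular, so $X'$ is regular. By (W1), $T^*X'$ is the pull-back of $T^*X$.

By Néron desingularization, $\mathcal O'$ is a filtered colimit of smooth $\mathcal O$-algebras. By smooth base change, the map $c$ for the immersion $H\to P$ of a test commutes with this extension. Its cone is constructible, and generizations lift under flat maps. Hence failing tests remain failing.

The map $T^*X'\to T^*X$ is integral. It follows that $SS(\mathcal F)$ lies in the image of $SS(\mathcal F')$, and that $\dim SS(\mathcal F)\le\dim SS(\mathcal F')$.

We may therefore assume that $\mathcal O$ is finite over $\mathbf W(k)$, with $k$ algebraically closed. Choose a closed immersion $i:X\to\mathbf A^n_S$. The surjection $T^*\mathbf A^n_S|_{X_0}\to T^*X$ has fibres of dimension $n+1-d$. Lemma 2.2(d) and Proposition 6.2 give
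$$\dim\big(SS(\mathcal F)\smallsetminus\text{zero section}\big)+(n+1-d)\le n+1 .$$
The zero section also has dimension at most $d$. This proves Theorem B. ∎

## 7. An application: a Bertini theorem modulo $p^2$

**Corollary D.** *Let $k$ be algebraically closed and let $\mathcal F$ be a sheaf on $\mathbf A^n_{\mathbf W(k)}$, with $n\ge1$. There is a dense open subset of $\mathbf W_2(k)^{n+1}=\mathbf A^{2n+2}(k)$ with the following property. If $(\alpha_0,\dots,\alpha_n)\in\mathbf W(k)^{n+1}$ reduces into it, then the hyperplane $\alpha_0+\sum\alpha_it_i=0$ is $\mathcal F$-transversal near its special fibre.*

*Proof.* Write $l=\alpha_0+\sum\alpha_it_i$, and let $\alpha_{i0},\alpha_{i1}$ be the first two Witt components of $\alpha_i$. The rules for $\delta$ give
$$\delta l(x)=\sum_{i\ge1}\alpha_{i0}^p\,\delta t_i+\Big(\alpha_{01}+\sum_{i\ge1}\alpha_{i1}x_i^p+\Psi\Big)\delta p,$$
where $\Psi$ is a polynomial in $x$ and the $\alpha_{i0}$.

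For fixed $(x,\xi)$, the conditions $l(x)=0$ and $\delta l(x)=\xi$ leave only the $n$ parameters $\alpha_{11},\dots,\alpha_{n1}$ free. By Proposition 6.2, the coefficient vectors satisfying these conditions for some $(x,\xi)\in SS(\mathcal F)$ form a set of dimension at most $2n+1$.

Remove the closure of this set and the locus $\alpha_{10}=0$. The remaining hyperplanes are smooth and $SS(\mathcal F)$-transversal, so Theorem A applies. ∎

## References

Statements in Saito's papers are numbered as in the arXiv versions.

[AS] A. Abbes, T. Saito, *Ramification of local fields with imperfect residue fields*, Amer. J. Math. 124 (2002), 879–920.

[Be] A. Beilinson, *Constructible sheaves are holonomic*, Selecta Math. 22 (2016), 1797–1819.

[CS] A. Caraiani, P. Scholze, *On the generic part of the cohomology of compact unitary Shimura varieties*, Ann. of Math. 186 (2017), 649–766.

[Ha] S. Hattori, *Ramification theory and perfectoid spaces*, arXiv:1304.5895.

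[Hu] R. Huber, *Étale cohomology of rigid analytic varieties and adic spaces*, Vieweg, 1996.

[HY] H. Hu, E. Yang, *Relative singular support and the semi-continuity of characteristic cycles for étale sheaves*, arXiv:1702.06752.

[O] R. Ooe, *F-characteristic cycle of a rank 1 sheaf on an arithmetic surface*, Épijournal Géom. Algébrique 9 (2025), article 20.

[S1] T. Saito, *Graded quotients of ramification groups of local fields with imperfect residue fields*, arXiv:2004.03768.

[S2] T. Saito, *Frobenius–Witt differentials and regularity*, arXiv:2008.04728.

[S3] T. Saito, *Cotangent bundle and microsupports in the mixed characteristic case*, Algebra Number Theory 16 (2022), 335–368; arXiv:2006.00448.

[S4] T. Saito, *On singular supports in mixed characteristic*, arXiv:2501.07965.

[S5] T. Saito, *Wild ramification and the cotangent bundle*, J. Algebraic Geom. 26 (2017), 399–473.

[Sc] P. Scholze, *Étale cohomology of diamonds*, arXiv:1709.07343.

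[SW] P. Scholze, J. Weinstein, *Berkeley lectures on p-adic geometry*, Ann. of Math. Studies 207, 2020.
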